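\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CJ}{\mathcal J}
\newcommand{\BA}{\mathbb A}
\newcommand{\BP}{\mathbb P}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ff}{\mathbf f}
\newcommand{\Mloc}{\mathrm M^{\mathrm{loc}}_{\CG,\mu}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
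\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}
\title[The field of semi-stable reduction]{The field of semi-stable reduction of local models and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to unramified extension, the fields over which a local model has an equivariant semi-stable modification. The result covers Iwahori level for every essentially tame group, including exceptional groups and wild Weil restrictions. For odd $p$, it covers every parahoric level for the classical groups other than ramified unitary groups. In these cases there is a smallest such field, and we give it explicitly. For an unramified group and a parahoric contained in a hyperspecial subgroup, no extension at all is needed. As an application, a compact Shimura variety of abelian type with Iwahori level at an odd prime has semi-stable reduction if and only if inertia acts unipotently on its cohomology.
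\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}
Consider a Shimura variety with parahoric level at $p$. The singularities of its canonical integral model are governed by a local model $\Mloc$. This is a projective scheme attached to a reductive group $G$ over a $p$-adic field $F$, a parahoric group scheme $\CG$, and a minuscule class $\mu$ with reflex field $E$. Its generic fiber is a flag variety $X_\mu$. A $\CG$-equivariant resolution of $\Mloc$ gives a resolution of the integral model, and Pappas \cite{Pa} conjectured that one exists with a normal crossings special fiber.

A semi-stable resolution may require a base change. Yang, Zachos and Zhao \cite{YZZ1} constructed one over an explicit finite extension of $E$. They assume that $p$ is odd, that $\CG$ is maximal, and that $G$ is of PEL type with no ramified unitary factor. The purpose of this paper is to treat other levels and other groups, and to find exactly which extensions work.

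Let $F^\ur$ be the maximal unramified extension of $F$. Over $F^\ur$, the group $G^{\rm ad}$ is a product of factors $\Res_{K/F^\ur}G_0$ with $G_0$ absolutely simple. We assume throughout that $G$ is \emph{essentially tame}: the splitting field of each $G_0$ has degree $d$ prime to $p$, so that $d\in\{1,2,3\}$. This is automatic for $p\geq5$. There is no condition on $K$.

Call an embedding $\sigma\colon K\to\overline F$ \emph{active} if the component $\mu_\sigma$ of $\mu$ is non-trivial. The parahoric $\CG$ determines a facet $\ff$ in the building of $G_0$. Each vertex $y$ has an \emph{order} $n(y)$, the ramification index needed to split $G_0$ and make $y$ hyperspecial; see \S\ref{sec:loc}. For $d=1$ it is the usual label of $y$ in the affine Dynkin diagram. We consider the following condition, which also defines an integer $m$.

\begin{enumerate}
\item[$(\ddagger)$] Every factor having an active embedding is of one of these kinds:
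\begin{enumerate}
\item[(a)] $d\leq2$ and $\ff$ has a vertex of order $d$, or $d=3$ and $\ff$ is an alcove. Put $m=d$.
\item[(b)] $d=1$, $p\neq2$, all vertices of $\ff$ have even order, and one has order $2$. Put $m=2$.
\item[(c)] $d=1$, $p\neq3$, and $\ff$ is a vertex of order $3$. Put $m=3$.
\end{enumerate}
\end{enumerate}

Condition $(\ddagger)$ holds for \emph{every} Iwahori $\CG$. For odd $p$ it holds for \emph{every} parahoric $\CG$, provided that each $G_0$ is split of type $A$, $B$, $C$, $D$ or is of type ${}^2D$. This includes all groups considered in \cite{YZZ1}. Under $(\ddagger)$, choose uniformizers $\pi_K$ and set
\[
E^\sst=\text{the compositum of $E^\ur$ and the fields }\sigma(K)\bigl(\sigma(\pi_K)^{1/m}\bigr),\quad\sigma\text{ active}.
\]

\begin{thm}\label{thm:main}
Assume $(\ddagger)$, and let $E'$ be a finite extension of $E^\ur$. Then $\Mloc\otimes\CO_{E'}$ has a $\CG$-equivariant semi-stable modification if and only if $E^\sst\subset E'$. In that case the modification can be chosen projective.
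\end{thm}

Such a modification descends to a finite extension of $E$ inside $E'$. Thus Theorem \ref{thm:main} contains the main local theorem of \cite{YZZ1}. It also shows that the ramified quadratic extension used there cannot be avoided at the non-hyperspecial vertices of split symplectic and orthogonal groups. In the unramified case we obtain a more precise statement.

\begin{thm}\label{thm:unram}
Suppose that $G$ is unramified and that $\CG(\CO_F)$ is contained in a hyperspecial subgroup. Let $X$ be the corresponding flag scheme over $\CO_E$. Blow up $X$ successively along the strict transforms of the closures of the non-open $\CG$-orbits in its special fiber, in order of increasing dimension. The result is an equivariant semi-stable modification of $\Mloc$ over $\CO_E$.
\end{thm}

This is the construction of Genestier \cite{Ge}, who proved the statement for $\mathrm{GSp}_{2g}$ with $g\leq3$.

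Our global result includes an analogue of the semi-stable reduction criterion for abelian varieties.

\begin{thm}\label{thm:shimura}
Let $\Sh$ be a Shimura variety of abelian type, with parahoric level at $p>2$ and sufficiently small level away from $p$. Let $E$ be the completion of the reflex field at a place above $p$, and let $E'/E^\ur$ be finite.
\begin{enumerate}
\item If $(\ddagger)$ holds and $E^\sst\subset E'$, the canonical integral model has a projective semi-stable modification over $\CO_{E'}$.
\item Suppose that $\Sh$ is compact and that the level is Iwahori. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Sh_{E'}$ has a proper semi-stable model over $\CO_{E'}$;
\item[(ii)] $\Gal(\overline E/E')$ acts unipotently on $H^*(\Sh_{\overline E},\BQ_\ell)$, for a given $\ell\neq p$;
\item[(iii)] $E^\sst\subset E'$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{remark}
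One would like Theorem \ref{thm:main} for all $(G,\CG,\mu)$, and we do not prove this. For data of abelian type at odd $p$, the cases left out are the facets of ramified unitary groups that have no vertex of order $2$. Some facets of exceptional groups are also left out, as are the groups that are not essentially tame. For an arbitrary facet, \S\ref{sec:blow} still gives a resolution by a tame stack. We can remove its stabilizers without further base change only when they are killed by $2$.
\end{remark}

\subsection{Strategy of the proof}
As in \cite{YZZ1}, splitting models and a toric resolution of products reduce the existence statement to one embedding $\sigma$ at a time. Call a vertex $y$ of $\ff$ \emph{good} in each of the following cases:
\begin{itemize}
\item $n(y)\leq2$;
\item $n(y)=3$ and $\ff=\{y\}$;
\item $d=3$ and the reductive quotient at $y$ has type $A_2$ (then $n(y)=3$).
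\end{itemize}
In each case of $(\ddagger)$ there is a good vertex of order $m$. With the notation of \S\ref{sec:loc} and Definition \ref{def:poly}, the main step is the following.

\begin{thm}\label{thm:key}
Let $y$ be a good vertex of $\ff$, let $\CO=\CO_{E'}$, and let $t_0\in\CO$ have valuation a positive multiple of $n(y)$. Then every minuscule Schubert variety in the generic fiber of $\Gr_{t-t_0}$ has a $\CG_\ff|_{t=t_0}$-equivariant polystable model over $\CO$ that maps to $\Gr_{t-t_0}$.
\end{thm}

We do not blow up the local model, and we use no equations for it. We start from the smooth flag scheme, whose points are bundles on $\BP^1$ modified at a unit $t=\varepsilon$. Loop rotation moves $\varepsilon$ to $t_0$ and gives a rational map to the local model. Weighted blow-ups along the strata where the isomorphism class of the bundle jumps resolve this map. Because $\mu$ is minuscule, a vanishing statement for $H^1$ bounds the weights. At a good vertex they are $1$ and $2$, and the resulting stabilizers can be removed while keeping the special fiber reduced.

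For the converse, we use the monodromy of $X_\mu$ and of the fixed loci of suitable subgroups of $\CG$.

\subsection{Organization}
Part \ref{part1} recalls local models and reduces existence to Theorem \ref{thm:key}. Part \ref{part2} proves Theorems \ref{thm:key} and \ref{thm:unram}. Part \ref{part3} proves that $E^\sst$ is necessary. Part \ref{part4} treats Shimura varieties.

\part{Local models and splitting models}\label{part1}

\section{Canonical local models}\label{sec:loc}

Canonical local models are compatible with unramified base change, with products, and with passage to the adjoint group \cite[\S2]{YZZ1}. So from now on $G$ is adjoint, and we write $F$ and $E$ for $F^\ur$ and $E^\ur$. We write $\CO=\CO_{E'}$, with uniformizer $\pi$.

A \emph{modification} is a proper morphism from a flat $\CO$-scheme that is an isomorphism on generic fibers. A scheme is \emph{semi-stable} if it is regular and its special fiber is a reduced divisor with simple normal crossings.

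Fix a factor $\Res_{K/F}G_0$. Let $H$ be the split form of $G_0$ over $\CO_F$, with a pinning and maximal torus $T$. Let $\theta$ be the pinned automorphism of order $d$ defining $G_0$. Twisting $H$ by $\theta$ along the cover $u^d=t$ gives a reductive group $\underline G$ over $\CO_F[t^{\pm1}]$, whose fiber at $t=\pi_K$ is $G_0$.

Put $S=T^\theta$. We identify the apartment with $X_*(S)_{\mathbb R}$, using the pinning as origin and giving $t$ valuation $1$. Affine roots have the form $\psi=\alpha+r$ with $r\in\frac1d\BZ$. Each has a root subscheme $U_\psi\simeq\BA^1$ in the loop group. We may assume that $\ff$ lies in the closure of the standard alcove.

The \emph{order} $n(y)$ is the least positive multiple $n$ of $d$ with $ny\in X_*(S)$. The origin has order $d$. All vertices of a split classical group have order $1$ or $2$, and all vertices in type ${}^2D$ have order $2$. This justifies the assertions following $(\ddagger)$.

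Let $\CG_\ff$ be the Pappas--Zhu extension of $\underline G$ to $\CO_F[t]$ \cite{PZ}. It is smooth and affine with connected fibers, and $U_\psi$ consists of sections of $\CG_\ff$ exactly when $\psi(\ff)\geq0$. For a monic polynomial $Q$, let $\Gr_Q$ classify $\CG_\ff$-torsors on $\BA^1$ with a trivialization away from $Q=0$.

\begin{thm}[{\cite[Theorem 1.2 and the discussion after it]{AGLR}, \cite{GL}, \cite{Le}}]\label{thm:levin}
Let $Q$ be the minimal polynomial of $\pi_K$ over $F$. The canonical local model for $\Res_{K/F}G_0$ is the normalization of the closure of $X_\mu$ in $\Gr_Q\otimes\CO_E$.
\end{thm}

Table \ref{tab} lists the earlier results closest to ours. Further results, especially on ramified unitary groups, are surveyed in \cite[\S2]{YZZ1}. For the local models that are already semi-stable, see \cite{HPR}.

\begin{table}[htbp]
\centering\small
\begin{tabular}{p{0.24\textwidth}p{0.22\textwidth}p{0.44\textwidth}}
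\hline
Group & Level & Result\\
\hline
$\mathrm{GSp}_{2g}$ & Siegel parahoric & semi-stable, Faltings \cite{Fa97}\\
$\mathrm{GSp}_4$, $\mathrm{GSp}_6$ & Iwahori & semi-stable, Genestier \cite{Ge}\\
$\mathrm{GL}_N$, $\mu=\omega_2^\vee$ & arbitrary & toroidal, Faltings \cite{Fa01}\\
$\mathrm{GL}_4$, $\mathrm{GL}_5$, $\mu=\omega_2^\vee$ & Iwahori & semi-stable, G\"ortz \cite{Goe}, Gora \cite{Gora}\\
$\Res\mathrm{GL}_N$, $\Res\mathrm{GSp}_{2g}$ & special & smooth after base change, \cite{PR}\\
PEL, no ramified unitary factor & maximal & semi-stable after base change, \cite{YZZ1}\\
symplectic, orthogonal & maximal & regular with multiplicities $\leq2$, \cite{YZZ2}\\
\hline
\end{tabular}
\caption{Previous results}\label{tab}
\end{table}

\section{Splitting models}\label{sec:split}

\begin{defn}\label{def:poly}
Let $N$ be a flat projective $\CO$-scheme with an action of a smooth group scheme and an equivariant ample line bundle. We call $N$ \emph{polystable} if it has invariant effective Cartier divisors $D_{ij}$, with $\sum_jD_{ij}=\operatorname{div}(\pi^{e_i})$ and $e_i\geq 1$, satisfying the following condition. Near each point of the special fiber, suitable equations $x_{ij}$ of the divisors through that point define a smooth morphism to
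\begin{equation}\label{eq:poly}
\prod_i\Spec\CO[x_{ij}]_j\big/\bigl(\textstyle\prod_jx_{ij}-\pi^{e_i}\bigr).
\end{equation}
\end{defn}

\begin{lemma}[{cf.\ \cite{KKMS,Ha}}]\label{lem:poly}
A polystable scheme has a projective equivariant semi-stable modification.
\end{lemma}

\begin{proof}
Form \eqref{eq:poly} using all the indices $(i,j)$. It is the toric $\CO$-scheme of a product of dilated standard simplices. Take as coordinates $c_a$ the partial sums of the barycentric coordinates on these simplices. The hyperplanes $c_a\in\BZ$ and $c_a-c_b\in\BZ$ cut out a regular unimodular triangulation. This gives a semi-stable blow-up of \eqref{eq:poly} along a monomial ideal. A monomial ideal is unchanged when the $x_{ij}$ are multiplied by units. It therefore defines an invariant ideal on $N$, which we blow up.
\end{proof}

The next construction is the splitting model of Pappas and Rapoport \cite{PR}, with resolved factors.

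\begin{prop}\label{prop:split}
Theorem \ref{thm:key} implies the existence statement of Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
Products of polystable schemes are polystable. By Lemma \ref{lem:poly}, it suffices to find a polystable modification for one factor $\Res_{K/F}G_0$.

Let $\sigma_1,\dots,\sigma_r$ be the active embeddings and put $t_i=\sigma_i(\pi_K)$. Since $E^\sst\subset E'$, the element $t_i$ lies in $\CO$ and has valuation divisible by $m$. Theorem \ref{thm:key} gives a polystable model $N_i\to\Gr_{t-t_i}$ of $X_{\mu_{\sigma_i}}$. The positive loop group at $t_i$ acts on $N_i$ through $\CG_i=\CG_\ff|_{t=t_i}$. The map to $\Gr_{t-t_i}$ is equivariant, since it is so on the generic fiber.

Start with $\widetilde N_0=\Spec\CO$ and the trivial torsor $\CE^{(0)}$ on $\BA^1$. Given $\widetilde N_{i-1}$ and a torsor $\CE^{(i-1)}$ on $\BA^1\times\widetilde N_{i-1}$, put
\[
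\widetilde N_i=\CE^{(i-1)}|_{t=t_i}\times^{\CG_i}N_i .
\]
The map $N_i\to\Gr_{t-t_i}$ defines a modification $\CE^{(i)}$ of $\CE^{(i-1)}$ along $t=t_i$. The ample bundles and the invariant divisors descend to these twisted products. Locally in the smooth topology, $\widetilde N_r$ is $\prod N_i$. Hence it is polystable, and in particular normal.

The torsor $\CE^{(r)}$ is trivialized away from $Q=0$. This gives a map $\widetilde N_r\to\Gr_Q$ that identifies the generic fiber with $X_\mu$. By Theorem \ref{thm:levin} it lifts to $\Mloc\otimes\CO$. The positive loop group along $Q=0$ acts on $\widetilde N_r$ through automorphisms of $\CE^{(0)}$. This action factors through $\CG\otimes\CO$ on the generic fiber, and so everywhere by flatness.
\end{proof}

\part{Semi-stable resolutions}\label{part2}

In this part $H$ may be any split adjoint group. We fix a vertex $y$ of $\ff$, put $n=n(y)$, and write
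\[
t_0=\varepsilon\varpi^n,\qquad\varepsilon\in\CO^\times,\quad\varpi\text{ a positive power of }\pi .
\]

\section{Bundles on the projective line}\label{sec:bun}

\subsection{The thick flag scheme}
Extend $\CG_\ff$ to a group scheme $\overline\CG$ on $\BP^1_\CO$. At $\infty$, use the parahoric that contains $U_\psi$ exactly when $\psi(y)\leq0$. Let $\Bun$ be the stack of $\overline\CG$-torsors; it is smooth over $\CO$. Let $J$ be the group $B\mapsto\overline\CG(B[\![t^{-1}]\!])$. Let $Z\to\Bun$ be the $J$-torsor of trivializations on the formal disc at $\infty$.

This is Kashiwara's thick flag scheme \cite{Ka}; see also \cite{Fa03}. It is separated, since extending an isomorphism from the formal disc to $\BP^1$ is a closed condition. Equivalently, $Z$ classifies $\CG_\ff$-torsors on $\BA^1$ trivialized on the punctured disc at $\infty$. So the loop group $B\mapsto\underline G(B(\!(t^{-1})\!))$ acts on $Z$.

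For $w$ in the Iwahori--Weyl group, let $z_w\in Z(\CO)$ be the translate of the trivial point by $w$, and let $\CE_w$ be its torsor. We use the Birkhoff decomposition: \emph{over an algebraically closed field, every $\overline\CG$-torsor is isomorphic to some $\CE_w$}. See \cite{He} and \cite[\S1]{HNY}.

Let $\Gm$ act on loops by
\[
(\lambda\cdot g)(u)=\lambda^{ny}\,g(\lambda^{n/d}u)\,\lambda^{-ny}.
\]
This scales $U_\psi$ by $\lambda^{n\psi(y)}$. It induces actions on $Z$ and $\Bun$, and it fixes each $z_w$. Functions on $J$ have weights $\leq0$. The fixed subgroup $J^0\subset J$ is the reductive group generated by $S$ and the $U_\psi$ with $\psi(y)=0$. Put
\[
\Psi_w=\{\psi\mid\psi(y)>0,\ \psi(w\ff)<0\},\qquad V_w=\prod_{\psi\in\Psi_w}U_\psi .
\]
Thus $V_w$ is an affine space whose coordinates $v_\psi$ have positive weights $n\psi(y)$. The \v Cech complex for $\BA^1$ and the disc at $\infty$ shows that the root vectors indexed by $\Psi_w$ form a basis of $H^1(\ad\CE_w)$. For a geometric point of $Z$ with torsor $\CE$, put $\delta=\dim H^1(\ad\CE)$.

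\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item There is a $\Gm$-stable closed subgroup $J_w\subset J$ such that $(j,v)\mapsto jvz_w$ identifies $J_w\times V_w$ with an open subscheme $\Omega_w\subset Z$.
\item The map $V_w\to\Bun$ is smooth. Its tangent map at the origin is an isomorphism onto $H^1(\ad\CE_w)$.
\item On $\Omega_w$ we have $\delta\leq|\Psi_w|$, with equality exactly on $J_w\times\{0\}$. Every geometric point $z$ lies in some $\Omega_w$ with $|\Psi_w|=\delta(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The functor $Z$ does not depend on the parahoric chosen at $\infty$. Use for a moment the one defined by $\psi(\ff)\leq0$. The trivial torsor then has no $H^1$, so it defines an open substack. Its automorphism group is the Levi factor of this parahoric. Hence the orbit of $z_1$ under the pro-unipotent radical is free and open. Translate by $w$, and split the conjugated radical according to the sign of $\psi(y)$.

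(2) The tangent map was computed above. The smooth locus is open, is $\Gm$-stable and contains the origin. So it is all of $V_w$.

(3) Work in a geometric fiber. The automorphism group of $\CE_{w'}$ is smooth, because its Lie algebra is spanned by the tangent spaces of $S$ and of the $U_\psi$ that it contains. So the point $\CE_{w'}$ has codimension $|\Psi_{w'}|$ in $\Bun$. By (2), its preimage in $V_w$ has the same codimension, if non-empty. This preimage is $\Gm$-stable. If it contains a point $v\neq0$, it has positive dimension, so $|\Psi_{w'}|<|\Psi_w|$.

Finally let $z\in Jz_w$. Then $\lim_{\lambda\to\infty}\lambda\cdot z$ lies in $J^0z_w$. The Weyl translates of a big cell cover $J^0$. Hence this limit lies in $\Omega_{w'w}$ for some $w'$ fixing $y$. As $\Omega_{w'w}$ is open and $\Gm$-stable, it contains $z$. Also $|\Psi_{w'w}|=|\Psi_w|$.
\end{proof}

\subsection{Weighted filtrations}
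Fix $r\geq1$. The locus $Z^{\leq r}$ where $\delta\leq r$ is open, and the locus $Z^r$ where $\delta=r$ is closed in it. Suppose $|\Psi_w|=r$. Let $I_q(w)\subset\CO(\Omega_w)$ be generated by the monomials of weight $\geq q$ in the $v_\psi$. Since functions on $J_w$ have weights $\leq0$, it contains all homogeneous functions of weight $\geq q$.

\begin{lemma}\label{lem:filt}
Let $U=\Spec B$ have a $\Gm$-action. Let $e\colon U\to Z$ be equivariant, and suppose that it maps the set $V(B_{>0})$ into $Z^r$. Then $I_q(w)\CO_U\subset B_{\geq q}\CO_U$ on $e^{-1}(\Omega_w)$.

Consequently the $I_q(w)$, together with the unit ideal outside $Z^r$, glue to ideals $I^r_q$ on $Z^{\leq r}$. These are stable under $J$ and $\Gm$.
\end{lemma}

\begin{proof}
Let $x\in e^{-1}(\Omega_w)$. If $x\notin V(B_{>0})$, the right side is the unit ideal at $x$. Otherwise $x_0=\lim_{\lambda\to\infty}\lambda\cdot x$ exists. The point $e(x)$ lies in $J_w\times\{0\}$, where such limits exist, so $e(x_0)\in\Omega_w$.

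The stable open set $e^{-1}(\Omega_w)$ thus contains the fixed point $x_0$. It therefore contains $\Spec B[1/h]$ for some $h$ of weight zero that is non-zero at $x_0$, and hence at $x$. On this open set the generators of $I_q(w)$ pull back to homogeneous functions of weight $\geq q$. This proves the inclusion.

For the last assertion, take $U=\Omega_{w'}$ and $U=J\times\Omega_{w'}$ with $|\Psi_{w'}|=r$.
\end{proof}

\subsection{The flag scheme and the bound on weights}
The group $\underline G|_{t=\varepsilon}$ is reductive over $\CO$. Let $X\subset\Gr_{t-\varepsilon}$ be a minuscule Schubert scheme; it is a smooth flag scheme. Its points are modifications of the trivial torsor $\CE_1$ at $t=\varepsilon$. This gives a map $\iota\colon X\to Z$.

On the generic fiber, the action of $\varpi^{-1}$ turns a modification at $\varepsilon$ into one at $t_0$. We choose $X$ so that this identifies $X_{E'}$ with the Schubert variety of Theorem \ref{thm:key}.

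\begin{prop}\label{prop:weights}
\begin{enumerate}
\item The map $X\to\Bun$ is smooth.
\item Suppose that $y$ is good. There is an open subset $Z'\subset Z$, stable under $J$ and $\Gm$ and containing $\iota(X)$, with the following property. If $z_w\in Z'$, all weights of $V_w$ are at most $\min(n,2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\CE$ be the torsor of a geometric point of $X$. Since $y\in\overline\ff$, we have $\Psi_1=\emptyset$. So $H^1(\ad\CE_1)=0$, and $H^1$ also vanishes for any bundle containing $\ad\CE_1$ with torsion quotient.

(1) The tangent space of $X$ is $(\ad\CE+\ad\CE_1)/\ad\CE$. The tangent map is the boundary map to $H^1(\ad\CE)$. It is surjective because $H^1(\ad\CE+\ad\CE_1)=0$.

(2) Since the modification is minuscule, $(\ad\CE)(\varepsilon)$ contains $\ad\CE_1$. Therefore $H^1((\ad\CE)(\infty))=0$. For the torsor $\CE_w$, this vanishing says:
\begin{equation}\label{eq:v1}
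\text{no $\psi$ satisfies }\psi(y)>1\text{ and }\psi(w\ff)<0 .
\end{equation}
We can repeat the argument for a second associated bundle. Take the adjoint representation with the lattice $\psi(y)\geq0$ at $0$, and with the Lie algebra of the pro-unipotent radical of $J$ at $\infty$. For $\CE_1$ these lattices are complementary, so $H^1$ vanishes. Hence for $\CE$ it vanishes after a twist by $\CO(\infty)$. For $\CE_w$, this second vanishing says:
\begin{equation}\label{eq:v2}
\text{no $\psi$ satisfies }\psi(y)\geq1\text{ and }\psi(wy)<0 .
\end{equation}

Let $Z'$ be the open set where both vanishing statements hold, and let $z_w\in Z'$. By \eqref{eq:v1}, the weights of $V_w$ are at most $n$. If $\ff=\{y\}$, they are at most $n-1$ by \eqref{eq:v2}. This settles the first two kinds of good vertices.

For the third kind, the relative root system is $G_2$. The long affine roots are $\beta+\BZ$, and they take values in $\pm\frac13+\BZ$ at $y$ and at $wy$. Suppose that $\psi\in\Psi_w$ has weight $3$, so $\psi(y)=1$. By \eqref{eq:v2} we have $\psi(wy)=0$, so the gradient $\alpha$ of $\psi$ is short. Now $\alpha(y-wy)=1$, and $3\alpha$ is a sum of two long roots. So some long root $\beta$ satisfies $\beta(y-wy)\geq\frac32$. Choose $\psi'$ with gradient $\beta$ and $\psi'(y)\in\{\frac43,\frac53\}$. Then $\psi'(wy)\leq\frac16$, and therefore $\psi'(wy)<0$. This contradicts \eqref{eq:v2}.
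\end{proof}

\section{The sequence of weighted blow-ups}\label{sec:blow}

We now extend the map $\varpi^{-1}\cdot\iota$ over the special fiber. The procedure is an algebraic form of the compactification by broken flow lines in Morse theory. We present each weighted blow-up by a $\Gm$-torsor over it. Put
\[
S_i=\Spec\CO[s_1,\dots,s_i,\varpi_i]/(s_1\cdots s_i\varpi_i-\varpi).
\]

\subsection{The construction}
Let $k$ be the maximum of $\delta$ on $\iota(X)$. For $0\leq i\leq k$ we construct an $S_i$-scheme $Y_i$ and a map $e_i\colon Y_i\to Z$ such that:
\begin{enumerate}
\item[(A$_i$)] the induced map $Y_i\to\Bun\times S_i$ is smooth;
\item[(B$_i$)] $\delta\circ e_i\leq k-i$ on the locus $\varpi_i=0$.
\end{enumerate}
We start with $Y_0=X$, $e_0=\iota$ and $\varpi_0=\varpi$. Condition (A$_0$) is Proposition \ref{prop:weights}(1).

Suppose $i<k$ and put $r=k-i$. By (B$_i$), the ideals
\begin{equation}\label{eq:J}
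\CJ_q=\sum_{l\geq0}\varpi_i^{\,l}\,I^r_{q-l}\CO_{Y_i}
\end{equation}
are defined near $\varpi_i=0$. Extend them by the unit ideal elsewhere. Let $Y_{i+1}$ be the open subscheme of $\Spec\bigoplus_{q\in\BZ}\CJ_qs^{-q}$ on which some element of positive degree $q$ is non-zero. Thus $[Y_{i+1}/\Gm]$ is the weighted blow-up of $Y_i$ along $\CJ_\bullet$. Set
\[
s_{i+1}=s,\qquad\varpi_{i+1}=\varpi_i/s,\qquad e_{i+1}=s^{-1}\cdot e_i .
\]

\begin{lemma}\label{lem:step}
The map $e_{i+1}$ is a morphism, and {\rm(A$_{i+1}$)} and {\rm(B$_{i+1}$)} hold.
\end{lemma}

\begin{proof}
The locus $s\neq0$ is $(Y_i\setminus V(\CJ_1))\times\Gm$, and there the claims are clear.

Consider a point of the center $V(\CJ_1)$. Near it, $e_i=(j,v)$ takes values in some $\Omega_w$ with $|\Psi_w|=r$, and $v$ vanishes at the point. By (A$_i$) and Lemma \ref{lem:cells}(2), the map
\begin{equation}\label{eq:chart}
Y_i\longrightarrow V_w\times S_i
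\end{equation}
given by $v$ is surjective on tangent spaces relative to $S_i$. So it is smooth near the point. Hence $Y_{i+1}$ is locally obtained by adjoining $s$, $\varpi_{i+1}$ and coordinates $v'_\psi$ subject to
\begin{equation}\label{eq:coords}
v_\psi=s^{n\psi(y)}v'_\psi,\qquad\varpi_i=s\varpi_{i+1},\qquad(v',\varpi_{i+1})\neq0 .
\end{equation}
In particular, $v'$ makes it smooth over $V_w\times S_{i+1}$.

In these coordinates $e_{i+1}=(s^{-1}\cdot j,v')$. This is regular, because functions on $J_w$ have weights $\leq0$. Its image in $\Bun$ is the image of $v'$, so Lemma \ref{lem:cells}(2) gives (A$_{i+1}$). Where $\varpi_{i+1}=0$ we have $v'\neq0$, so Lemma \ref{lem:cells}(3) gives (B$_{i+1}$).
\end{proof}

Put $Y=Y_k$ and $s_{k+1}=\varpi_k$, so that $s_1\cdots s_{k+1}=\varpi$. The generic fiber of $Y$ is $X_{E'}\times\Gm^k$, with coordinates $\varpi_1,\dots,\varpi_k$ on the torus. Let $\BT=\Gm^k$ scale these coordinates through characters $\chi_1,\dots,\chi_k$. Put $\chi_0=\chi_{k+1}=0$.

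The ideals $I^r_q$ are $\Gm$-stable, so this action extends to $Y$. The map $e_i$ is equivariant through $\chi_i$, and $s_i$ has weight $\chi_{i-1}-\chi_i$. The stack $[Y/\BT]$ is obtained from $X$ by $k$ weighted blow-ups supported in the special fiber.

\begin{prop}\label{prop:map}
The map $X_{E'}\to\Gr_{t-t_0}$ extends to a $\BT$-invariant morphism $Y\to\Gr_{t-t_0}$.
\end{prop}

\begin{proof}
Near $\varpi_k=0$, the map $e_k$ takes values in charts $\Omega_w=J_w$, by (B$_k$). So $\varpi_k^{-1}\cdot e_k$ is a morphism $Y\to Z$. On the generic fiber it equals $\varpi^{-1}\cdot\iota$.

Over an affine open $\Spec B\subset Y$ we thus have a torsor $\CE$ on $\BP^1_B$ with a section over $B[\![t^{-1}]\!]$. After inverting $\pi$, the section extends to the complement of $t=t_0$. The torsor $\CE$ is affine over $\BP^1_B$. Since $B$ is $\CO$-flat, for $z=(t-t_0)^{-1}$ we have
\[
B[1/\pi][z]\cap B[\![z]\!]=B[z].
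\]
Hence the section extends to the complement of $t=t_0$ over $B$.
\end{proof}

\subsection{Equivariance}
We have $\psi(y)\geq0$ whenever $\psi(\ff)\geq0$. Consequently, conjugation by $a^{ny}$ extends to a homomorphism
\[
c_a\colon\CG_\ff|_{a^nt}\longrightarrow\CG_\ff|_t\qquad\text{over }\CO[a,t].
\]
Indeed it extends on the big cell, which is fiberwise dense. Taking $a=\varpi$ and $t=\varepsilon$ gives a homomorphism $\rho\colon\CG_\ff|_{t_0}\to\underline G|_\varepsilon$. So $\CG_\ff|_{t_0}$ acts on $X$. On the generic fiber this is the natural action on the Schubert variety in $\Gr_{t-t_0}$.

\begin{prop}\label{prop:equiv}
This action lifts to $Y$. The lift commutes with $\BT$ and fixes the functions $s_i$.
\end{prop}

\begin{proof}
Let $g$ be the universal point of $\CG_\ff|_{t_0}=\Spec B$. By smoothness it lifts to a section $\tilde g$ on the formal neighborhood of $t=t_0$. Fix $q\geq1$ and put $\overline B=B/\varpi^q$. Then $\tilde g$ gives a point of $\CG_\ff(\overline B[\![t]\!])$. Define
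\[
g_a=c_a\bigl(\tilde g(a^nt)\bigr)\in\CG_\ff\bigl(\overline B[a,t]/(a^q)\bigr).
\]
This is a polynomial loop, so it acts on $Z$. We have $\lambda\cdot g_a=g_{\lambda a}$ and $g_0\in J^0$. Moreover $g_\varpi(\varepsilon)=\rho(g)$, so that
\begin{equation}\label{eq:compat}
g_\varpi\circ\iota=\iota\circ\rho(g)\quad\text{modulo }\varpi^q .
\end{equation}
In particular $\rho(g)$ preserves $\delta$ on the special fiber of $X$.

Give $a$ weight $1$, and apply Lemma \ref{lem:filt} to the map
\[
\Spec\overline B[a]/(a^q)\times\Omega_w\to Z,\qquad(a,z)\mapsto g_az,
\]
where $|\Psi_w|=r$. It shows that $g_a^*I^r_{q'}\subset\sum_la^lI^r_{q'-l}$ for all $q'$. Now put $a=\varpi$ and use \eqref{eq:compat}. We find that $\rho(g)$ preserves the ideal
\begin{equation}\label{eq:JX}
\sum_l\varpi^lI^r_{q-l}\CO_X,
\end{equation}
since that ideal contains $\varpi^q$. Here we work away from the points of the special fiber with $\delta>r$.

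Suppose that the action has been lifted to $Y_i$. Where $s_1\cdots s_i$ is invertible, the ideal \eqref{eq:J} is the pull-back of \eqref{eq:JX}, so it is invariant there. By \eqref{eq:chart}, the sheaf $\CO_{Y_i}/\CJ_q$ is locally a successive extension of copies of the structure sheaf of the center. The center is smooth over $(\CO/\varpi)[s_1,\dots,s_i]$. So $s_1\cdots s_i$ is a non-zero-divisor on $B\otimes\CO_{Y_i}/\CJ_q$, and $\CJ_q$ is invariant everywhere.

The action therefore lifts to $Y_{i+1}$. The remaining assertions can be checked on the generic fiber.
\end{proof}

\section{Removing the stabilizers}\label{sec:stab}

\begin{proof}[Proof of Theorem \ref{thm:key}]
If $z_w\in Z'$, then $\Omega_w\subset Z'$. By induction, every $e_i$ takes values in $Z'$. So all exponents $n\psi(y)$ in \eqref{eq:coords} are $1$ or $2$, by Proposition \ref{prop:weights}.

\emph{The stabilizers.} By \eqref{eq:coords}, $Y$ is covered by stable open sets that embed equivariantly in the product of $X$ with a representation of $\BT$. The weights of this representation are among
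\[
\chi_{i-1}-\chi_i,\qquad\chi_i,\qquad2\chi_i .
\]
The stabilizer $D$ of a point is the common kernel of the weights of the coordinates that are non-zero there. For each $i\leq k$, either $s_i\neq0$ or $(v',\varpi_i)\neq0$. By induction on $i$ we get $D\subset\BT[2]$.

An element of $\BT[2]$ is determined by the set of $s_i$ whose sign it changes. So we identify $\BT[2]$ with the group of even subsets of $\{1,\dots,k+1\}$. (When $p=2$, read ``element'' as ``homomorphism from $\mu_2$''.) The non-trivial weights above become the parity of the intersection with a singleton or with an initial segment.

Any two singletons or initial segments are nested or disjoint. Hence the common kernel of any collection of these characters consists of the subsets that meet each block of some partition in an even set. Call a subgroup obtained as such a common kernel \emph{special}. A special subgroup is generated by the pairs $\gamma_{ij}=\{i,j\}$ that it contains.

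\emph{The blow-ups.} Let $F_{ij}\subset Y$ be the fixed scheme of $\gamma_{ij}$. It lies in $s_i=s_j=0$, and it is stable under $\BT$ and $\CG_\ff|_{t_0}$. Order the pairs arbitrarily, and blow up the strict transforms of the $F_{ij}$ one after another. Call the result $Y'$, and let $N$ be the coarse space of $[Y'/\BT]$.

The scheme $N$ is a projective equivariant modification of $X$. It has an equivariant ample bundle, built from the anticanonical bundle of $X$ and the exceptional divisors. It maps to $\Gr_{t-t_0}$ by Proposition \ref{prop:map}.

\emph{Local structure.} Consider a closed point of the special fiber of $Y$, with stabilizer $D$. We use (A$_k$) and Luna's lemma for diagonalizable groups \cite{AT}. \'Etale locally on the coarse space, $[Y/\BT]$ is the quotient by $D$ of
\[
\Spec\CO[x_1,\dots,x_b,z_1,\dots,z_c]/(x_1\cdots x_b-\varpi).
\]
Here the $x$'s are, up to units, the $s_i$ vanishing at the point. Every coordinate is invariant or has one of the characters listed above.

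We claim that, on every standard chart at every stage of the blow-up sequence, $D=R\times D'$ with the following properties.
\begin{itemize}
\item $R$ is generated by one reflection for each exceptional coordinate. This reflection changes the sign of that coordinate only.
\item $D'$ is special. It fixes the exceptional coordinates, and acts on the others through the listed characters.
\item $\varpi$ is the product of the squares of the exceptional coordinates and of the remaining transforms of the $x$'s.
\item The strict transform of $F_{ij}$ is empty unless $\gamma_{ij}\in D'$. In that case it is the zero locus of the $\gamma_{ij}$-odd coordinates.
\end{itemize}
This holds initially, with $D'=D$.

Suppose we blow up the locus belonging to $\gamma=\gamma_{ij}\in D'$. Consider the chart in which a $\gamma$-odd coordinate $x$, of character $\eta$, becomes exceptional. The other odd coordinates are divided by $x$. We have $D'=\langle\gamma\rangle\times\ker\eta$, and $\gamma$ now changes the sign of $x$ only. The group $\ker\eta$ is special, and it acts on each new coordinate as on the old one. Exactly two of the $x$'s are $\gamma$-odd, so $x$ occurs in $\varpi$ with exponent $2$. The fixed locus of a pair outside $\ker\eta$ lies in $x=0$, so its strict transform misses this chart. This proves the claim.

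At the end, $D'$ contains no pair, so it is trivial. Taking invariants under $R$ replaces each exceptional coordinate by its square. Then $\varpi$ is a product of distinct coordinates. The corresponding Cartier divisors on $N$ descend from the strict transforms of $s_i=0$ and from twice the exceptional divisors. They are globally defined and invariant. Hence $N$ is polystable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unram}]
The blow-up sequence is defined over the original ring $\CO_E$, and the assertions can be checked over its strict henselization. Apply the construction to all simple factors at once. Take $y$ to be the given hyperspecial point, $n=1$ and $t_0=\varpi=\pi$.

All weights are $1$. So $\BT$ acts freely, and $Y/\BT$ is obtained from $X$ by ordinary blow-ups. It is semi-stable by (A$_k$). It maps equivariantly to $\Mloc$ by Propositions \ref{prop:map} and \ref{prop:equiv} and Theorem \ref{thm:levin}.

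By the last part of the proof of Proposition \ref{prop:equiv}, the centers are the strict transforms of the closures of the loci $\delta=r$ in the special fiber of $X$. It remains to identify these loci. A point $\xi$ gives an $H$-bundle on $\BP^1$ of type $\mu$, together with a fixed parabolic reduction at $0$. The automorphisms of the bundle act on its fiber at $0$ through the full stabilizer of $\xi$. So the isomorphism class of the pair is the relative position of these two parabolics, that is, the $\CG$-orbit of $\xi$. By Proposition \ref{prop:weights}(1), $\delta$ is the codimension of this orbit.
\end{proof}

\begin{remark}
For $\mathrm{GL}_N$ the induction can be seen by hand. Up to the Borel subgroup, a subspace near the Schubert cell of $w\subset\{1,\dots,N\}$ has a basis $e_a+\sum_{b>a,\,b\notin w}v_{ba}e_b$, for $a\in w$. In the lattice $\langle\pi^{-1}e_1,\dots,\pi^{-1}e_i,e_{i+1},\dots,e_N\rangle$, the entries with $a\leq i<b$ are divided by $\pi$. The substitution $v=sv'$, $\pi=s\pi'$ leaves these quotients unchanged and multiplies the other entries by $s$. One is left with the same problem for $(v',\pi')$, near a larger cell.

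Gora \cite{Gora} reports computations indicating that his version of Genestier's candidate fails in general. We have not compared his centers with ours, which include the Schubert divisors.
\end{remark}

\part{Obstructions}\label{part3}

\section{Necessity of the base change}\label{sec:nec}

\begin{lemma}\label{lem:mono}
Suppose that $\Gal(\overline E/E')$ acts unipotently on $H^*(X_{\mu,\overline E},\BQ_\ell)$. Then, for every active $\sigma$, the field $E'$ contains $\sigma(K)(\sigma(\pi_K)^{1/d})$.
\end{lemma}

\begin{proof}
The group $G$ is quasi-split. The classes of the Schubert varieties form a basis of the cohomology. The Galois group permutes them as it permutes the Weyl orbit of $\mu$. A unipotent permutation matrix is the identity, so this orbit is fixed pointwise.

The orbit spans the rational cocharacter space of the product of the active geometric factors. Hence the Galois group preserves each active factor and fixes its Dynkin diagram. This means that $\sigma(K)\subset E'$ and that $G_0\otimes_\sigma E'$ is split.
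\end{proof}

\begin{lemma}\label{lem:fixed}
Let $N$ be a proper semi-stable $\CG$-equivariant model of $X_{\mu,E'}$. Let $A$ be the product of a split torus and a finite group of order prime to $p$, acting through a homomorphism to $\CG$. Then every connected component of $X_{\mu,E'}^A$ has an $E'$-point.
\end{lemma}

\begin{proof}
The closure of the component meets the special fiber. At a closed point of the intersection, write the completed local ring of $N$ as
\[
\widehat\CO[\![x_1,\dots,x_b,z_1,\dots,z_c]\!]/(x_1\cdots x_b-\pi).
\]
Since $\CG$ has connected fibers, $A$ preserves each ideal $(x_i)$. As $A$ is linearly reductive, we may assume that each $x_i$ is an eigenvector and that the $z$'s span a representation.

The $x_i$ are invertible on the generic fiber, which contains fixed points. So they are invariant. Hence $N^A$ is cut out by the non-trivial isotypic part of the span of the $z$'s. Thus the closure of our component is semi-stable. Its special fiber has a smooth point, which lifts because $\CO$ is strictly henselian.
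\end{proof}

The finite groups used next are generated by almost commuting pairs, as in \cite{BFM}.

\begin{prop}\label{prop:label}
Let $N$ be as in Lemma \ref{lem:fixed}, and suppose that all active embeddings take values in $E'$. Consider a factor with $d=1$. Let $l\in\{2,3\}$ be different from $p$ and divide the order of every vertex of $\ff$. Then $\sigma(\pi_K)$ is an $l$-th power in $E'$ for every active $\sigma$ of this factor.
\end{prop}

\begin{proof}
The simple affine roots with label prime to $l$ vanish on $\ff$. The roots in the rational span of their gradients define a Levi subgroup $L\subset G_0$. Since $G_0$ has a non-trivial minuscule coweight, the affine Dynkin diagrams give the following possibilities.
\[
\begin{array}{c|c|c|c|c}
l&G_0&\text{these affine roots}&L&V\\ \hline
2&B,\ C&A_1^2&B_2&M_2\oplus K\\
2&D,\ E_6,\ E_7&A_1^4&D_4&M_2\oplus M_2\\
3&E_6,\ E_7&A_2^3&E_6&M_3\oplus M_3\oplus M_3
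\end{array}
\]
These affine roots give a homomorphism from a product $\Gamma$ of copies of $\mathrm{SL}_l(\CO_K)$ to the parahoric. In the building of $L^{\rm ad}$, the group $\Gamma$ fixes exactly one point. Its reductive quotient has the type in the third column, so it is not hyperspecial.

Let $C$ be the connected center of $L$. For each active $\sigma$, choose a Weyl conjugate of $\mu_\sigma$ that is not central in $L$. It gives a component $X'$ of $X_{\mu_\sigma}^C$, defined over $K$. This is a three-dimensional quadric, a six-dimensional quadric, or the Cayley plane. It lies in $\BP(V)$, where $V$ is the representation in the last column. On each matrix block, two factors of $\Gamma$ act by left and right multiplication.

For $l=2$, the quadric is $\lambda_1q_1+\lambda_2q_2=0$. Here $q_i$ is the determinant on a matrix block, or the square on $K$. For $l=3$, the variety $X'$ is the singular locus of the cubic
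\[
\lambda_1\det a+\lambda_2\det b+\lambda_3\det c-\lambda\operatorname{tr}(abc),\qquad\lambda_1\lambda_2\lambda_3=\lambda^3 .
\]
In both cases the valuation of $\lambda_1/\lambda_2$ is prime to $l$. Otherwise we could rescale the blocks and the form to make all coefficients units. Then $\Gamma$ would lie in a hyperspecial subgroup of $L^{\rm ad}(K)$.

Let $A_0\subset\mathrm{SL}_l(\CO_K)$ be the quaternion group if $l=2$, and the Heisenberg group of order $27$ if $l=3$. Embed it diagonally in $\Gamma$, so that it acts on each matrix block by conjugation. By Schur's lemma, $V^{A_0}$ consists of the scalars in each block. So $X'\cap\BP(V^{A_0})$ is given by
\[
\lambda_1a^2+\lambda_2b^2=0,\qquad\text{respectively}\qquad\lambda_1a^3=\lambda_2b^3=\lambda_3c^3=\lambda abc .
\]
It is therefore $\Spec K(\pi_K^{1/l})$. It is open and closed in $X'^{A_0}$.

Let $A$ be the product of $A_0$ and the maximal split subtorus of $\Res_{K/F}C$. Take the product of the subschemes just found over all active $\sigma$, and multiply by the flag varieties of the other factors. This gives a non-empty open and closed subscheme of $X^A_{\mu,E'}$. By Lemma \ref{lem:fixed} it has an $E'$-point. So each active $\sigma$ extends to an embedding $K(\pi_K^{1/l})\to E'$.
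\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence follows from Theorem \ref{thm:key} and Proposition \ref{prop:split}.

Conversely, suppose that an equivariant semi-stable modification exists over $\CO_{E'}$. Inertia acts unipotently on the cohomology of a variety with a proper semi-stable model \cite{RZ}. So Lemma \ref{lem:mono} applies. It shows that all active embeddings take values in $E'$, and it settles the factors of kind (a). Proposition \ref{prop:label} settles those of kinds (b) and (c).
\end{proof}

\part{Applications}\label{part4}

\section{Applications to Shimura varieties}

Let $\Sh$ be as in Theorem \ref{thm:shimura}, with group $\mathbf G$ and integral model $\mathscr S$. Data of abelian type have no triality factors, and $p$ is odd. So $\mathbf G_{\BQ_p}$ is essentially tame. Let $\CG$ be the associated parahoric of the adjoint group.

\subsection{Semi-stable integral models}

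\begin{proof}[Proof of Theorem \ref{thm:shimura}(1)]
By \cite[Theorem 1.1.2 and Corollary 1.1.3]{KPZ}, there is a smooth morphism $\mathscr S\to[\Mloc/\CG]$. Let $N$ be the modification constructed for Theorem \ref{thm:main}. Following \cite{Pa}, put
\[
\mathscr S^\sst=\mathscr S\times_{[\Mloc/\CG]}[N/\CG].
\]
The equivariant ample bundle on $N$ shows that $\mathscr S^\sst$ is projective over $\mathscr S\otimes\CO_{E'}$. The two schemes have the same generic fiber. Finally $\mathscr S^\sst$ is smooth over $[N/\CG]$, and $\CG$ preserves each component of the special fiber of $N$. So $\mathscr S^\sst$ is semi-stable.
\end{proof}

The same argument applies to Theorem \ref{thm:unram}. For example, Siegel varieties of any genus with Iwahori level at an odd prime have semi-stable models over $\BZ_p$.

\subsection{The cohomological criterion}

\begin{proof}[Proof of Theorem \ref{thm:shimura}(2)]
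When $\Sh$ is compact, $\mathscr S$ is proper. In the Hodge type case this is proved in \cite{MP}. In general, the geometric components of $\mathscr S$ are constructed in \cite{KPZ} as finite quotients of components of such models. So (iii) implies (i), by part (1). Next, (i) implies (ii) by \cite{RZ}.

Assume (ii). We use Hirzebruch's proportionality argument. The standard principal bundle gives a morphism $\Sh\to[X_\mu/\mathbf G^{\rm ad}]$ defined over the reflex field \cite[Chapter III]{Mi}. The geometric cohomology of the target surjects onto that of $X_\mu$. The kernel is generated by the characteristic classes of $\mathbf G^{\rm ad}$ of positive degree. These vanish on $\Sh$, because the principal bundle is flat. We obtain a Galois-equivariant ring homomorphism
\[
H^*(X_{\mu,\overline E},\BQ_\ell)\longrightarrow H^*(\Sh_{\overline E},\BQ_\ell).
\]
It sends the canonical class of $X_\mu$ to that of $\Sh$, which is ample. So it is non-zero in top degree, and it is injective by Poincar\'e duality on $X_\mu$.

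Hence Lemma \ref{lem:mono} applies. At Iwahori level $m=d$ for every factor, so $E^\sst\subset E'$.
\end{proof}

\end{document}
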